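\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Gr}{\mathrm{Gr}^W}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\git}{/\!/}

\title{Character varieties of reductive groups:\\ the curious hard Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the mixed Hodge structure of character varieties of surfaces. Hausel and Rodriguez-Villegas conjectured, and Mellit proved, that the generic character varieties of $\mathrm{GL}_n$ satisfy a ``curious'' hard Lefschetz theorem, centred on a weight instead of a degree. The $P=W$ conjectures predict the same for the intersection cohomology of the character varieties of every reductive group. We prove this prediction without any genericity assumption, and in particular for all closed surfaces of genus at least two. The proof starts from a decomposition into tori. The symplectic form is shown to be nondegenerate on each of them by the method that Bell, Casteels and Launois used to find the dimension of the strata in quantum Schubert cells.
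\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group over $\C$, let $g\geq 0$ and $k\geq 1$ be integers, and let $\cC_1,\dots,\cC_k$ be conjugacy classes of $G$. The $G$-local systems on a surface of genus $g$ with $k$ punctures are described by the affine variety $\Rep$ of solutions in $G$ of
\[
[a_1,a_1']\cdots[a_g,a_g']\,c_1\cdots c_k=1 .
\]
A solution is \emph{irreducible} if no proper parabolic subgroup contains all its entries. Let $M^\circ\subset\Rep\git G$ be the set of irreducible solutions with $c_p\in\cC_p$ for all $p$, and let $M$ be the normalisation of its closure. If $g\geq2$, $k=1$ and $\cC_1=\{1\}$, then the irreducible solutions are dense \cite{Li}. In that case $M$ is the normalisation of the character variety of the closed surface, and has the same intersection cohomology.

Hausel and Rodriguez-Villegas \cite{HRV} conjectured that the twisted character varieties of $\mathrm{GL}_n$ satisfy a hard Lefschetz theorem with respect to the weight filtration. Mellit \cite{Me} proved this, and more generally treated generic semisimple classes in $\mathrm{GL}_n$. The search for an explanation of this symmetry led de Cataldo, Hausel and Migliorini \cite{dCHM} to the $P=W$ conjecture, since proved for $\mathrm{GL}_n$ in \cite{MS,HMMS}.

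For other groups the character variety of a closed surface is singular, and in general no twisting makes it smooth. De Cataldo and Maulik \cite{dCM} proposed a version of $P=W$ for intersection cohomology, which implies a curious hard Lefschetz theorem for $IH^*(M)$. Felisetti and Mauri \cite{FM} proved that version for the character varieties of $\mathrm{GL}_n$ and $\mathrm{SL}_n$ that have a symplectic resolution, and Mauri \cite{Ma} computed the intersection cohomology in rank two. For general groups and generic regular classes, Kamgarpour, Nam, Whitbread and Giannini \cite{KNWG} showed that the point count is palindromic, which is a numerical consequence of the Lefschetz property. We know of no earlier proof of the property itself for a closed surface of genus at least two and a simple group outside type $A$.

Our main result is the following.

\begin{thm}\label{main}
Assume that the semisimple parts of the elements of $\cC_1,\dots,\cC_k$ have connected centralisers, and set $d:=\dim M$. Then $IH^*(M)$ is of Hodge--Tate type, and there is a class $\kappa\in H^2(M,\C)$ such that
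\[
\kappa^j:\ \Gr_{d-2j}IH^m(M,\C)\longrightarrow \Gr_{d+2j}IH^{m+2j}(M,\C)
\]
is an isomorphism for all $m$ and all $j\geq0$.
\end{thm}

The assumption on centralisers always holds for closed surfaces, and it holds for all classes when the derived group of $G$ is simply connected. The class $\kappa$ is built from the usual symplectic form. We do not prove any form of $P=W$ itself.

The proof has two parts. In Section \ref{tori} we add a flag at each puncture and cut the resulting variety into products of tori and affine spaces. This strategy is due to Mellit \cite{Me}, and was refined by Su \cite{Su}; the pieces are modelled on those of Deodhar \cite{De}. One must then show that the symplectic form is nondegenerate on each torus. Mellit does this with a covering surface built from permutations, which is special to $\mathrm{GL}_n$. We use the idea of Bell, Casteels and Launois \cite{BCL} instead. They consider a word $w$ in the Weyl group, a subword $w^\Delta$, and a large skew-symmetric matrix of inner products of roots. A telescoping sum turns a vector in its kernel into a single weight carried along the word, and the kernel turns out to be $\ker(w+w^\Delta)$. In our situation the weight is carried around a puncture and comes back with its sign changed, so it vanishes.

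In Section \ref{nongeneric} we deal with non-generic classes. The point is that the first part applies to the whole family obtained by letting the eigenvalues vary. An inequality between weights then shows that the cohomology of the moduli space of stable objects cannot jump in this family. Springer theory gives Theorem \ref{main}; it was used in a similar way for generic classes of $\mathrm{GL}_n$ in \cite{Le,Me}.

The following conventions are in force.
\begin{enumerate}
\item[$(i)$] Varieties are complex, and cohomology has rational coefficients unless others are indicated. We use Saito's mixed Hodge modules \cite{Sa}.
\item[$(ii)$] $[X/H]$ is a quotient stack, and $X\git H$ is a categorical quotient.
\item[$(iii)$] An \emph{affine fibration of rank $a$} is a smooth morphism all of whose fibres are isomorphic to $\A^a$.
\item[$(iv)$] The \emph{pieces} of a finite filtration by closed subsets are its successive differences.
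\end{enumerate}

\section{Local systems with flags}

\subsection{Notation}\label{notation}

Fix a Borel subgroup $B=TN$ of $G$, and set $r:=\dim T$ and $\nu:=\dim N$. Fix an invariant symmetric form $\langle\ ,\ \rangle$ on $\mathfrak g$ that is rational and positive definite on the cocharacters of $T$. Levi subgroups containing $T$ inherit this form.

Let $\cV=\cV(G)$ be the variety of tuples $(\rho,F_1,\dots,F_k)$, where $\rho\in\Rep$ and $F_p\in G/B$ is fixed by $c_p$. Move $F_k$ to the base point, and write $F_p=h_pB$ and $c_p=h_pb_ph_p^{-1}$. This leads to the variety $V=V(G)$ of solutions of
\begin{equation}\label{word}
a_1a_1'a_1^{-1}a_1'^{-1}\cdots a_ga_g'a_g^{-1}a_g'^{-1}\ h_1b_1h_1^{-1}\cdots h_{k-1}b_{k-1}h_{k-1}^{-1}\ b_k=1,
\end{equation}
with $a_i,a_i',h_p\in G$ and $b_p\in B$. Let $\mu:V\to T^k$ record the images of the $b_p$ in $B/N=T$, and set $V_t:=\mu^{-1}(t)$.

The word (\ref{word}) has $n:=2E+k$ letters, where $E:=2g+k-1$. These are the $E$ \emph{free letters} $a_i,a_i',h_p$, their inverses, and the $b_p$. Read cyclically, it has $n$ \emph{gaps} between consecutive letters. For $p<k$ we give the label $p$ to the two gaps next to $b_p$, and we give the label $k$ to all other gaps. An element $\beta\in B^k$ acts on a letter $f$ lying between gaps labelled $p$ and $q$ by $f\mapsto\beta_pf\beta_q^{-1}$. With this action, $[V/B^k]=[\cV/G]$.

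Define a permutation $\sigma$ of the gaps as follows. If $f$ is a free letter or the inverse of one, then $\sigma$ sends the gap after $f$ to the gap before $f^{-1}$. It sends the gap after $b_p$ to the gap before $b_p$. By inspection of (\ref{word}), \emph{the gaps with a given label form a single cycle of $\sigma$}.

\begin{lem}\label{coker}
Let $\Phi:G^E\times\prod_pt_pN\to G$ be the map given by the left side of \eqref{word}. At a point of $V_t$, a vector orthogonal to the image of $d\Phi$ lies in the Lie algebra of the stabiliser of the corresponding point of $\cV$.
\end{lem}

\begin{proof}
Let $y$ be such a vector. Varying $a_1$ and $a_1'$ shows that $\mathrm{Ad}_{a_1}^{-1}y$ is fixed by $a_1'$ and by $a_1$. Hence $y$ is fixed by both. Continuing along the word, $y$ is fixed by all $a_i,a_i'$ and by $c_1,\dots,c_{k-1}$, and therefore by $c_k$. Varying $b_p$ shows that $y$ is orthogonal to $\mathrm{Ad}_{h_p}\mathfrak n$, where $h_k:=1$. So $y\in\mathrm{Ad}_{h_p}\mathfrak b$.
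\end{proof}

\subsection{The Lefschetz property}

\begin{defn}
Let $H$ be a finite-dimensional graded mixed Hodge structure, and let $\omega$ be an operator of degree $2$ on $H\otimes\C$ that raises weights by at most $4$. Let $D$ be even. We call $H$ \emph{Lefschetz of centre $D$} if it is of Hodge--Tate type and $\omega^j:\Gr_{D-2j}H^m\to\Gr_{D+2j}H^{m+2j}$ is bijective over $\C$ for all $m$ and all $j\geq0$.
\end{defn}

If $X$ is a variety or a Deligne--Mumford quotient stack, then $H^2(X)$ has weights at most $4$. So any $\omega\in H^2(X,\C)$ acts in this way, and we call $X$ Lefschetz if $H_c^*(X)$ is. This depends only on the image of $\omega$ in $\Gr_4$. The property passes to $\omega$-stable direct summands, to duals and to tensor products. The next lemma is taken from \cite{Me,LS}.

\begin{lem}\label{formal}
\begin{enumerate}
\item Let $Z$ be closed in $X$. If two of $X$, $Z$ and $X\setminus Z$ are Lefschetz of centre $D$, then so is the third.
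\item Let $X\to X'$ be an affine fibration of rank $a$, so that $H^*(X)=H^*(X')$. Then $X$ is Lefschetz of centre $D+2a$ if and only if $X'$ is Lefschetz of centre $D$.
\item A torus of dimension $D$, with the class of a nondegenerate invariant two-form, is Lefschetz of centre $D$.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 is the five lemma, as $\Gr$ is exact. Part 2 follows from $H_c^*(X)=H_c^{*-2a}(X')(-a)$. Part 3 is the Lefschetz theorem for the exterior algebra of a symplectic vector space.
\end{proof}

\subsection{The two-form of a word}

For maps $f_1,\dots,f_n$ from a manifold to $G$, set
\[
(f_1|f_2):=\langle f_1^{-1}df_1\wedge df_2\,f_2^{-1}\rangle,\qquad
(f_1|\cdots|f_n):=\sum_j(f_1\cdots f_{j-1}|f_j).
\]
We recall the standard rules for these forms \cite{AMM,Me}.
\begin{enumerate}
\item[(a)] Merging the letters $f_j$ and $f_{j+1}$ into their product subtracts $(f_j|f_{j+1})$.
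\item[(b)] $d(f_1|\cdots|f_n)=\sum_jf_j^*\eta-(f_1\cdots f_n)^*\eta$. Here $\eta$ is a multiple of the Cartan three-form; it vanishes on $B$ and changes sign under inversion.
\item[(c)] The form is unchanged by $f_j\mapsto\lambda_{j-1}f_j\lambda_j^{-1}$ with constant $\lambda_j\in G$. If $f_1\cdots f_n=1$, then its contraction with the vector field $f_j\mapsto\xi_{j-1}f_j-f_j\xi_j$ is
$-\sum_j\big(\langle\xi_{j-1},df_j\,f_j^{-1}\rangle+\langle\xi_j,f_j^{-1}df_j\rangle\big)$.
\end{enumerate}

Let $\omega$ be the form of the word (\ref{word}) on the smooth variety $G^E\times B^k$, and let $\Phi$ be the product of its letters. By (b), $d\omega=-\Phi^*\eta$. Write $\eta=d\eta'$ on a ball around $1\in G$. Then $\omega+\Phi^*\eta'$ is closed near $V$, and defines a class in $H^2(V,\C)$, again written $\omega$. On any manifold mapping to $V$ this class is represented by the form $\omega$. In (c) the terms for $f$ and $f^{-1}$ cancel, so on such a manifold
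\begin{equation}\label{moment}
\iota_\xi\,\omega=-2\sum_p\langle\xi_p,d\log\mu_p\rangle\qquad(\xi\in\ft^k).
\end{equation}
The same construction and the same formula apply to the longer words of Section \ref{tori}, whose extra letters are constant or lie in $N$.

\subsection{Stability}\label{stability}

The variety $\cV$ is projective over the affine variety $\Rep$. A tuple $\theta=(\theta_1,\dots,\theta_k)$ of strictly dominant rational weights defines an ample linearisation, and so a semistable locus $\cV^{ss}$. Let $V^{ss}\subset V$ be the corresponding open set. It is empty unless the connected centre of $G$ acts trivially on the linearisation. In that case we have the stratification of Kempf, Hesselink, Kirwan and Ness.

\begin{thm}[See {\cite{Ki}, \cite[\S2.1]{HL}}]\label{KN}
The set $\cV\setminus\cV^{ss}$ has a finite filtration by closed subsets with pieces $G\times^P\cV^+$ of the following form. There is a non-central cocharacter $\xi$ of $T$, with parabolic subgroup $P=LU$. Let $\mathcal Z$ be the part of the fixed locus $\cV^\xi$ lying over one component of $((G/B)^k)^\xi$. Let $\mathcal Z^{ss}$ be its $L$-semistable locus for the restricted linearisation, twisted by a rational character of $L$. Then $\cV^+$ is the set of points $v$ such that $\lim_{z\to0}\xi(z)v$ exists and lies in $\mathcal Z^{ss}$.
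\end{thm}

Suppose that $G$ is semisimple. Call $\theta$ \emph{generic} if $\sum_p(w_p\theta_p)(\varpi^\vee)\neq0$ for all Weyl group elements $w_p$ and all fundamental coweights $\varpi^\vee$. The Hilbert--Mumford weight is linear on the cone of cocharacters attached to a parabolic subgroup containing $\rho$, and for generic $\theta$ it is nonzero on the edges of that cone. So semistable points are then stable, and we write $\cV^s$ and $V^s$. Every point with $\rho$ irreducible is stable. By Lemma \ref{coker}, the map $\mu:V^s\to T^k$ is smooth. The quotient $Y:=\cV^s/G=V^s/B^k$ is projective over $\Rep\git G$. Both $Y$ and its fibres $Y_t$ over $T^k$ have only finite quotient singularities, and $Y_t$ has pure dimension
\[
d_0:=(2g-2)\dim G+2k\nu .
\]

\section{Decomposition into tori}\label{tori}

\subsection{Notation and main proposition}

Set $D_G:=(2g+2k-2)\dim G$. The goal of this section is the following result.

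\begin{prop}\label{total}
\begin{enumerate}
\item For every isogeny $T'\to T^k$, the variety $V\times_{T^k}T'$ is Lefschetz of centre $D_G$.
\item Let $G$ be semisimple. For all $t$ in a dense open subset of $T^k$, the stack $[V_t/T^k]$ is Lefschetz of centre $D_G-2kr$, for any class in $H^2_{T^k}(V_t,\C)$ that lifts $\omega$.
\end{enumerate}
\end{prop}

Choose a Weyl group element $u_f$ for each free letter $f$, and denote this choice by $\bu$. Set $\ell:=\sum_fl(u_f)$. Fix a reduced decomposition of each $u_f$, and lift it to $\dot u_f=\dot s_1\cdots\dot s_l$. We modify the word (\ref{word}) in stages.
\begin{enumerate}
\item $\widehat V$ is the variety of solutions obtained by inserting a new letter from $N$ in each of the $n$ gaps.
\item $\widehat V_\bu\subset\widehat V$ is defined by $f\in Bu_fB$ for every free letter $f$.
\item $R'_\bu\subset\widehat V_\bu$ is defined by $f=\dot u_f\tau_f$ and $b_p=t_p$, with $\tau_f,t_p\in T$.
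\item $R_\bu$ is obtained by spelling out $f$ as $\dot s_1,\dots,\dot s_l,\tau_f$ and $f^{-1}$ as $\tau_f^{-1},\dot s_l^{-1},\dots,\dot s_1^{-1}$, and inserting a letter from $N$ in each of the $2\ell$ new gaps.
\end{enumerate}
Thus $R_\bu$ is the variety of solutions of
\begin{equation}\label{long}
m_1n_1m_2n_2\cdots m_Kn_K=1,\qquad K:=n+2\ell,
\end{equation}
where $n_j\in N$. Each $m_j$ is a \emph{torus letter} $\tau_f^{\pm1}$ or $t_p$, or a constant \emph{reflection letter} lifting the reflection in a simple root $\alpha_j$. The last letter is $m_K=t_k$. The torus $T^k$ acts on all these varieties; the elements of $T$ acting in the new gaps are determined by requiring the reflection letters to be fixed.

There are $T^k$-equivariant isomorphisms over $T^k$
\begin{equation}\label{isos}
\widehat V\simeq V\times N^n,\qquad
\widehat V_\bu\simeq R'_\bu\times\A^{(E+k)\nu+\ell},\qquad
R_\bu\simeq R'_\bu\times N^{2\ell}.
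\end{equation}
For the first, note that if $x\in N$ fills the gap after $f$, then the substitution $f'=fx$ moves $x$ to the gap before $f'^{-1}$. So the new letters can be pushed along the cycles of $\sigma$ until they are absorbed by the $b_p$. For the second, write $f=x\dot u_f\tau_fx'$ with $x\in N\cap\dot u_fN^-\dot u_f^{-1}$ and $x'\in N$, write $b_p=t_px''$, and absorb $x,x',x''$ into the adjacent letters from $N$. The third is obtained in the same way, because $\dot s_1N\cdots\dot s_lN\subset N\dot u_fN$ for a reduced word.

In each case the zero section is the obvious inclusion, and along it the forms of the two words agree. So the classes $\omega$ correspond under (\ref{isos}).

\subsection{Two technical lemmas}

\begin{lem}\label{cells}
The variety $R_\bu$ has a finite filtration by closed $T^k$-stable subsets whose pieces $Z$ are as follows. There is a set $J$ of positions of reflection letters. Put $\bar m_j:=\alpha_j^\vee(z_j)$ with $z_j\in\C^*$ if $j\in J$, and $\bar m_j:=m_j$ otherwise. Let $Z_0$ be the variety of all $(\tau_f,t_p,z_j)$ with $\bar m_1\cdots\bar m_K=1$. Then $Z_0$ is a torus, and there is an equivariant affine fibration $Z\to Z_0$ of rank $a$, with
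\begin{equation}\label{count}
\dim Z_0+2a=r(E+k-1)+2(K-1)\nu-2\ell .
\end{equation}
It has an equivariant section along which $\omega=(\bar m_1|\cdots|\bar m_K)$.
\end{lem}

\begin{proof}
Define $\pi_j\in N_G(T)$ by $m_1n_1\cdots m_jn_j\in N\pi_jN$, with $\pi_0=1$, and let $w_j$ be its image in the Weyl group. If $m_j$ is a torus letter, then $\pi_j=\pi_{j-1}m_j$.

Let $m_j$ be a reflection letter, and put $\alpha:=\alpha_j$. We parametrise the root subgroups so that the following identity from $\mathrm{SL}_2$ holds:
\begin{equation}\label{sl2}
x_\alpha(z)\,m_j\,x_\alpha(z^{-1})=x_{-\alpha}(z^{-1})\,\alpha^\vee(z).
\end{equation}
Write $m_1n_1\cdots m_{j-1}n_{j-1}=x\,\pi_{j-1}\,x_\alpha(z)\,x'$ with $x\in N$ and $x'\in N\cap m_jNm_j^{-1}$. If $w_{j-1}\alpha<0$, then $z$ is well defined, and it is a coordinate on $n_{j-1}\in N$ once the earlier letters are fixed. There are three cases.
\begin{itemize}
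\item \emph{Up}: $w_{j-1}\alpha>0$. Then $\pi_j=\pi_{j-1}m_j$.
\item \emph{Down}: $w_{j-1}\alpha<0$ and $z=0$. Then $\pi_j=\pi_{j-1}m_j$.
\item \emph{Stay}: $w_{j-1}\alpha<0$ and $z\neq0$. Then $\pi_j=\pi_{j-1}\alpha^\vee(z)$, by (\ref{sl2}).
\end{itemize}
Separating these cases for $j=1,2,\dots$ in turn gives the filtration. Let $J$ be the set of stays, with coordinates $z_j$. Then $\pi_j=\bar m_1\cdots\bar m_j$. Equation (\ref{long}) requires $\pi_K=1$, and it then determines $n_K$. On a nonempty piece $w_K=1$, and the condition $\pi_K=1$ determines $t_k$. So $Z_0\simeq T^{E+k-1}\times(\C^*)^J$.

Let $e$ be the number of downs. Each down and each stay uses one coordinate of $n_1,\dots,n_{K-1}$, so $a=(K-1)\nu-e-|J|$. Since $w_K=1$, there are also $e$ ups, and $2e+|J|=2\ell$. This gives (\ref{count}).

To define the section, place $x_{\alpha_j}(z_j)$ just before and $x_{\alpha_j}(z_j^{-1})$ just after each stay $m_j$. Make no other insertion from $N$, except for $n_K$. This is equivariant. Splitting a letter from $N$ into two does not change $\omega$, because $\mathfrak n$ is isotropic. Nor does merging the three letters on the left of (\ref{sl2}), because a holomorphic two-form in one variable is zero. After these changes the $j$th partial product has the form $x\pi_{j-1}$, with $x\in N$, just before the $j$th letter is applied. Its left logarithmic derivative is $\pi_{j-1}^{-1}d\pi_{j-1}$ modulo $\mathfrak n':=\mathrm{Ad}_{\pi_{j-1}}^{-1}\mathfrak n$. The right logarithmic derivative of the $j$th letter is $d\bar m_j\,\bar m_j^{-1}$ modulo $\mathfrak n'$, since at a stay the root space of $-\alpha_j$ lies in $\mathfrak n'$. Now $\mathfrak n'$ is orthogonal to $\ft+\mathfrak n'$, so this letter contributes $(\pi_{j-1}|\bar m_j)$. The final letter $n_K$ contributes zero.
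\end{proof}

The next proof adapts the argument of \cite[Section 3]{BCL}. The reflection letters form the word, and those outside $J$ form the subword.

\begin{lem}\label{nondeg}
The form $(\bar m_1|\cdots|\bar m_K)$ on $Z_0$ is invariant and nondegenerate.
\end{lem}

\begin{proof}
Describe a tangent vector $v$ by the logarithmic derivatives $v_j\in\ft$ of the $\bar m_j$. Thus $v_j\in\C\alpha_j^\vee$ at a stay, $v_j=0$ at the other reflection letters, and the entries at $\tau_f$ and $\tau_f^{-1}$ are opposite. Set
\[
\gamma_j:=w_{j-1}(v_j),\qquad S_j:=\gamma_1+\dots+\gamma_j .
\]
The only other constraint on $v$ is $S_K=0$. The form has constant coefficients:
\[
\omega(v,v')=\sum_{i<j}\big(\langle\gamma_i,\gamma_j'\rangle-\langle\gamma_i',\gamma_j\rangle\big)
=\sum_j\langle S_{j-1}+S_j,\gamma_j'\rangle .
\]
Suppose that $v$ is in its kernel. Then there is $\lambda\in\ft$ such that $\sum_j\langle S_{j-1}+S_j+2\lambda,\gamma'_j\rangle=0$ for all $v'$, whether or not $S'_K=0$. Attach to the gap after $m_j$ the vector
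\[
y_j:=w_j^{-1}(S_j+\lambda).
\]
This is consistent with the cyclic reading, as $y_0=y_K=\lambda$. At a stay or a torus letter we have $y_j-y_{j-1}=v_j$, and the condition on $v$ reads
\begin{equation}\label{kernel}
\sum_j\langle y_{j-1}+y_j,v_j'\rangle=0\quad\text{for all }v'.
\end{equation}

We claim that $y_j=s_{\alpha_j}(y_{j-1})$ at \emph{every} reflection letter. Outside $J$ this follows from $w_j=w_{j-1}s_{\alpha_j}$ and $S_j=S_{j-1}$. At a stay, $y_j-y_{j-1}$ is proportional to $\alpha_j^\vee$, while $y_j+y_{j-1}$ is orthogonal to $\alpha_j^\vee$ by (\ref{kernel}). The claim follows.

Next let $m_i=\tau_f$ and $m_j=\tau_f^{-1}$. Then $y_i-y_{i-1}=y_{j-1}-y_j$, and (\ref{kernel}) gives $y_{i-1}+y_i=y_{j-1}+y_j$. Hence $y_i=y_{j-1}$ and $y_{i-1}=y_j$. The first equality says that $y$ takes the same value after $f$ as before $f^{-1}$. Applying $u_f$ to the second and using the claim, $y$ takes the same value before $f$ as after $f^{-1}$. Finally, at a letter $t_p$, equation (\ref{kernel}) gives $y_j=-y_{j-1}$.

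So, along each cycle of $\sigma$, the vector $y$ is unchanged at every step but one, where it changes sign. Therefore $y$ vanishes on the gaps of (\ref{word}). By the claim it vanishes on all gaps, and $v=0$.
\end{proof}

\subsection{Proof of Proposition \ref{total}}

The map $\mu:Z_0\to T^k$ is a homomorphism followed by a translation. So $Z_0\times_{T^k}T'$ is a disjoint union of tori, and by Lemma \ref{nondeg} it is Lefschetz of centre $\dim Z_0$. By Lemmas \ref{cells} and \ref{formal}, the cover of $R_\bu$ is Lefschetz with centre given by (\ref{count}). By (\ref{isos}), the cover of $\widehat V_\bu$ is Lefschetz of centre
\[
r(E+k-1)+2(K-1)\nu-2\ell-4\ell\nu+2(E+k)\nu+2\ell=D_G+2n\nu .
\]
This does not depend on $\bu$. The $\widehat V_\bu$ are the pieces of a filtration of $\widehat V\simeq V\times N^n$, and part 1 follows.

For part 2, choose $t$ outside $\mu(Z_0)$ for each of the finitely many $Z_0$ on which $\mu$ is not onto. On any other $Z_0$, the torus $T^k$ acts by translations. By (\ref{moment}) and Lemma \ref{nondeg}, the tangent space to an orbit is the $\omega$-orthogonal of $\ker d\mu$. So the stabilisers are finite. The quotient of the fibre $Z_{0,t}$ by $T^k$ is a disjoint union of tori of dimension $\dim Z_0-2kr$, on which $\omega$ induces a nondegenerate form. The cohomology of this quotient injects into that of $Z_{0,t}$. Hence any equivariant lift of $\omega$ restricts to the class of the induced form. All the maps used in part 1 are equivariant, so we conclude as before. \qed

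\subsection{An example}

Let $G=\mathrm{SL}_2$ and $g=k=1$, so that $V=\{(a,a'):[a,a']\in B\}$ and $D_G=6$. If $u_a$ or $u_{a'}$ is trivial, there is one piece and it has no stays. If both are nontrivial, there are two pieces, given by the sequences (up, down, up, down) and (up, stay, stay, down). For the last one, write $\tau,\tau',z_1,z_2$ for the logarithmic differentials of the coordinates. The nonzero $\gamma_j$ before the last letter are $-\alpha^\vee$ times $\tau,z_1,\tau',-\tau,z_2,-\tau'$. So the form is a nonzero multiple of
\[
2\,\tau\wedge\tau'+2\,\tau\wedge z_1+2\,\tau'\wedge z_2+z_1\wedge z_2,
\]
which has Pfaffian $-2$. Over $\mathbb F_q$ the five pieces give
\[
|V(\mathbb F_q)|=4q^2(q-1)^2+q(q-1)^4=q(q^2-1)^2 .
\]
This is symmetric about $q^3$, and it agrees with the value $|G|\,|B|\,(1+q^{-1})$ given by Frobenius's formula.

\section{Arbitrary conjugacy classes}\label{nongeneric}

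\subsection{The semistable locus}

\begin{prop}\label{ss}
For every reductive $G$, every $\theta$ and every isogeny $T'\to T^k$, the variety $V^{ss}\times_{T^k}T'$ is Lefschetz of centre $D_G$.
\end{prop}

\begin{proof}
We use induction on $\dim G$, and may assume that Theorem \ref{KN} applies. By Proposition \ref{total} and Lemma \ref{formal}, it suffices to treat the subset $V_\xi\subset V$ that corresponds to a piece $G\times^P\cV^+$.

The relevant component of the fixed flags is $\prod_pL\dot w_pB/B$. After conjugating $\xi$ we may take $\dot w_k=1$, and we choose the $w_p$ so that $L\cap\dot w_pB\dot w_p^{-1}=L\cap B$. Then $\mathcal Z=\cV(L)$. Embed $V(L)$ in $V$ by $h_p\mapsto h_p\dot w_p$ and $b_p\mapsto\dot w_p^{-1}b_p\dot w_p$. This preserves $\omega$ by rule (c), and changes $\mu$ by an automorphism of $T^k$.

Let $U^-$ be opposite to $U$, and put $N_p^+:=N\cap\dot w_p^{-1}U\dot w_p$ and $N_p^-:=N\cap\dot w_p^{-1}U^-\dot w_p$. Let $V^+$ be the set of points of $V$ that lie over $\cV^+$ and satisfy $h_p\in P\dot w_p$ for all $p$. Since $P\dot w_pB\simeq P\dot w_p\times N_p^-$, we have
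\[
V_\xi\simeq V^+\times\prod_pN_p^- .
\]
Taking limits under $\xi$ gives a retraction $V^+\to V(L)^{ss}$ that preserves $\mu$. Over a point of $V(L)^{ss}$, the unknowns range over $U^E\times\prod_pN_p^+$, and they satisfy one equation with values in $U$. In exponential coordinates this equation is homogeneous for the positive weights given by $\xi$. Its linear part is the part of $d\Phi$ of positive weight.

By Lemma \ref{coker}, the cokernel of this linear part is dual to a subspace of $\mathrm{Lie}\,U^-$ that lies in the Lie algebra of the stabiliser of a point of $\cV^+$. That stabiliser is contained in $P$, because the piece is $G\times^P\cV^+$. So the linear part is onto. Locally on the base, the components of the equation are therefore part of a homogeneous coordinate system, and $V^+\to V(L)^{ss}$ is an affine fibration.

As $\dim N_p^++\dim N_p^-=\dim U$, the map $V_\xi\to V(L)^{ss}$ is an affine fibration of rank $(E+k-1)\dim U$. By induction, the cover of $V_\xi$ is Lefschetz of centre $D_L+2(E+k-1)\dim U=D_G$.
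\end{proof}

\subsection{A vanishing theorem}

From now on $G$ is semisimple and $\theta$ is generic, until we return to reductive groups in the last step. Let $L_\chi$ denote the rank one local system on a torus attached to a character $\chi$ of its fundamental group. On $\C^*$ we write $L_z$, with $z\in\C^*$.

We need the theorem of Budur and Wang \cite{BW}: on a smooth quasi-projective variety, the rank one local systems with nonzero cohomology form a finite union of torsion translates of subtori of the character group.

\begin{prop}\label{vanish}
We have $H^*(V^s,\mu^*L_\chi)=0$ for all but finitely many $\chi$.
\end{prop}

\begin{proof}
Put $X:=V^s$, and suppose that the statement is false. By \cite{BW} there are a character $\chi$ of finite order and a nontrivial homomorphism $e:T^k\to\C^*$ such that $\mathcal L_z:=\mu^*(L_\chi\otimes e^*L_z)$ has nonzero cohomology for every $z$. Choose a cocharacter $\xi$ of $T^k$ that corresponds to a nonzero multiple of $e$ under $\langle\ ,\ \rangle$. Let $S=\C^*$ act on $X$ through $\xi$. This action is proper, with finite stabilisers. Set
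\[
H:=H^*(X,\mathcal L_z),\qquad C:=H_S^*(X,\mathcal L_z)=H^*(X/S,\mathcal L_z).
\]
Both are finite-dimensional. Let $\epsilon\in H^1_S(X,\C)$ be the class of $d\log(e\circ\mu)$.

As $z$ varies, $C$ is computed by a bounded complex of free $\C[z^{\pm1}]$-modules of finite rank. Up to a nonzero scalar, multiplication by $\epsilon$ is the Bockstein map for the first order variation of $z$. It therefore vanishes for all but finitely many $z$. Fix a root of unity $z$ for which it vanishes.

Now $H$ and $C$ are eigenspaces in the cohomology of finite covers, so they carry weight filtrations. By Proposition \ref{ss} and Poincar\'e duality, the operator $\omega$ on $H$ satisfies the Lefschetz isomorphisms with centre $D:=2\dim X-D_G$. Consider the Gysin sequence
\[
\cdots\to C(-1)\xrightarrow{\ u\ }C\xrightarrow{\ \pi^*\ }H\xrightarrow{\ \pi_*\ }C(-1)\xrightarrow{\ u\ }\cdots .
\]
On invariant forms, $\pi^*\pi_*$ is a nonzero multiple of $\iota_\xi$, and $\pi^*$ is injective on $H^1_S(X,\C)$. So (\ref{moment}) shows that $\pi_*\omega$ is a multiple of $\epsilon$. Hence $\pi_*(\omega\cup\pi^*x)=\pi_*\omega\cup x=0$ for all $x\in C$. This means that $A:=\pi^*C$ is stable under $\omega$.

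For a space $F$ with a weight filtration, set $\delta(F):=\sum_i(i-D)\dim\Gr_iF$, counting all degrees together. The Lefschetz isomorphisms give $\delta(H)=0$. Their restrictions to $A$ are injective, so $\delta(A)\geq0$, and therefore $\delta(H/A)\leq0$. On the other hand, the Gysin sequence gives an exact sequence
\[
0\to H/A\to C(-1)\to C\to A\to0
\]
that is strictly compatible with weights. Thus
\[
2\dim C=\delta(C(-1))-\delta(C)=\delta(H/A)-\delta(A)\leq0 .
\]
So $C=0$, and then $H=0$. This is a contradiction.
\end{proof}

\subsection{Independence of the eigenvalues}

The following lemma is a weak form of results of Gabber and Loeser \cite{GL}.

\begin{lem}\label{lisse}
Let $\cK$ be a bounded constructible complex on $(\C^*)^m$ such that $\cK\otimes L_\chi$ has no compactly supported cohomology for all but finitely many $\chi$. Then the restriction of $\cK$ to any coordinate line has locally constant cohomology sheaves.
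\end{lem}

\begin{proof}
First let $m=1$. For all but finitely many $z$, each perverse cohomology sheaf $\mathcal P$ of $\cK$ satisfies $H_c^i(\mathcal P\otimes L_z)=0$ for $i\neq0$. The hypothesis then forces $\mathcal P$ to have Euler characteristic zero. This number is the total dimension of the vanishing cycles of $\mathcal P$ at the points of $\C^*$, so $\mathcal P$ is locally constant. If moreover the cohomology vanishes for \emph{every} $z$, then $\cK=0$. Indeed, the top cohomology sheaf would otherwise have a rank one quotient, and a suitable twist would have nonzero $H^2_c$.

Let $q$ be the projection along one coordinate, and twist by $L_z$ in that coordinate. Applying induction to $Rq_!(\cK\otimes L_z)$ and then base change, we see for every $m$ that vanishing for all $\chi$ implies $\cK=0$. Under the hypothesis of the lemma, it follows that $Rq_!(\cK\otimes L_z)=0$ for all but finitely many $z$. Now apply the case $m=1$ to the fibres of $q$.
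\end{proof}

By (\ref{moment}), the form $\omega$ becomes equivariantly closed after adding a multiple of $\log\mu$. It therefore defines a $T^k$-equivariant class on $V^s\times_{T^k}\ft^k$, where $\ft^k\to T^k$ is the exponential map. Since $N$ is contractible and stabilisers are finite, this is a class on $Y\times_{T^k}\ft^k$. Let $\omega_t\in H^2(Y_t,\C)$ be its restriction to the fibre over any logarithm of $t$.

\begin{thm}\label{allt}
For every $t\in T^k$, the variety $Y_t$ with the class $\omega_t$ is Lefschetz of centre $d_0=\dim Y_t$. The mixed Hodge numbers of $H_c^*(Y_t)$ do not depend on $t$.
\end{thm}

\begin{proof}
Suppose first that $t$ is general. If $\rho$ lies in a maximal parabolic subgroup, then evaluating a fixed nontrivial character of that subgroup on the defining equation gives one of finitely many nontrivial relations between the $t_p$. So every point of $V_t$ is irreducible, and hence stable. The map $[V_t/T^k]\to[V_t/B^k]$ is an affine fibration of rank $k\nu$. By Proposition \ref{total}, $Y_t$ is Lefschetz of centre $D_G-2kr-2k\nu=d_0$.

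By Proposition \ref{vanish} and the Leray spectral sequence, $H^*(Y,\mu^*L_\chi)=H^*_{T^k}(V^s,\mu^*L_\chi)$ vanishes for all but finitely many $\chi$. As $Y$ is a rational homology manifold, the same holds with compact supports. Choose coordinates on $T^k$. By Lemma \ref{lisse}, the sheaves $R^m\mu_!\Q_Y$ are locally constant on every coordinate line.

These sheaves come from mixed Hodge modules. By \cite[Theorem 3.27]{Sa} they are therefore variations of mixed Hodge structure on each such line, with fibres $H_c^m(Y_t)$. In particular the weight filtration is locally constant, and so are the Hodge numbers. On the universal cover of the line, multiplication by $\omega_t$ is a map of local systems. So the Lefschetz property holds at all points of the line if it holds at one. Any $t$ is joined to a general point by changing one coordinate at a time.
\end{proof}

\subsection{Intersection cohomology}

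\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be semisimple. Choose $t_p\in T$ conjugate to the semisimple part of $\cC_p$, and consider the projective map $Y_t\to\Rep\git G$.

\emph{The fibres over irreducible points.} Let $\rho$ be an irreducible point of the image, with $c_p$ in the class $\cC_p'$. There are finitely many possible $\cC'=(\cC'_p)$. The flags fixed by $c_p$ on which it has eigenvalue $t_p$ form a Springer fibre for the centraliser of its semisimple part, because this centraliser is connected. That Springer fibre is connected, of dimension $\nu-\frac12\dim\cC_p'$ \cite{Sp}. So the fibre of $Y_t$ over $\rho$, which is a finite quotient of the product of these varieties, is connected of dimension
\[
c(\cC'):=\sum_p\big(\nu-\tfrac12\dim\cC_p'\big).
\]
The centraliser of $\rho$ is finite. By the argument of Lemma \ref{coker}, the irreducible points of type $\cC'$ form a variety of pure dimension
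\[
(2g-2)\dim G+\sum_p\dim\cC'_p=d_0-2c(\cC').
\]
Thus the map is semismall over the irreducible locus.

Let $Y'$ be the union of the connected components of $Y_t$ that meet this locus. Let $f:Y'\to\widetilde M$ be the Stein factorisation of $Y'\to\Rep\git G$; then $f$ is birational on each component. The preimage of $M^\circ$ in $\widetilde M$ maps bijectively to $M^\circ$. So its closure $\overline S$ has normalisation $M$, and $IH^*(\overline S)=IH^*(M)$.

\emph{The class descends.} The variety $G\times^Bt_pN$ has a $G$-invariant volume form, since $\det(\mathfrak g/\mathfrak b)\otimes\det\mathfrak n$ is the trivial character of $B$. The stable locus of $\cV$ over $t$ is a smooth fibre of an equivariant map $G^{2g}\times\prod_p(G\times^Bt_pN)\to G$. So it has an invariant volume form as well. Hence $Y'$ is locally a quotient by finite groups preserving a volume form. It thus has rational Gorenstein singularities and trivial canonical bundle. The Grauert--Riemenschneider theorem gives $R^1f_*\mathcal O=0$, and the exponential sequence then gives $R^1f_*\C=0$. So the sequence
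\[
0\to H^2(\widetilde M,\C)\to H^2(Y',\C)\to H^0(\widetilde M,R^2f_*\C)
\]
is exact. Replace $\omega_t$ by its component of type $(2,2)$ in Deligne's splitting, which does not change its image in $\Gr_4$. This component vanishes on the fibres of $f$, since they are projective and their $H^2$ has weights at most $2$. So it equals $f^*\tilde\kappa$ for a unique $\tilde\kappa\in H^2(\widetilde M,\C)$. Let $\kappa$ be the pullback of $\tilde\kappa$ to $M$.

\emph{The summand.} Put $c:=c(\cC)$, so that $d=d_0-2c$. By the decomposition theorem for Hodge modules, $Rf_*\Q[d_0]$ is a direct sum of shifted intersection complexes. Over the irreducible locus it is perverse. There, by semismallness, the summand with strict support a component of $\overline S$ is generically given by $R^{2c}f_*\Q$; see \cite{BM}. This local system is a permutation representation on the top-dimensional components of the fibres, twisted by $\Q(-c)$. It therefore has $\Q(-c)$ as a direct summand. Hence $IC_{\overline S}(-c)$ is a direct summand of $Rf_*\Q[d_0]$, and
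\[
IH_c^{*-2c}(M)(-c)\ \text{ is a direct summand of }\ H_c^*(Y') .
\]
The class $f^*\tilde\kappa$ comes from the base, so it respects this decomposition and acts on the summand by $\kappa$. By Theorem \ref{allt}, $IH_c^*(M)$ is Lefschetz of centre $d_0-2c=d$. By Poincar\'e duality, so is $IH^*(M)$.

\emph{Reductive groups.} Write $G=G'Z$, where $G'$ is the derived group and $Z$ is the connected centre, and put $F:=G'\cap Z$. If $M$ is nonempty, then $\cC_p=z_p\cC_p''$ for classes $\cC''_p$ of $G'$ and elements $z_p\in Z$ with product $1$. The classes $\cC''_p$ again satisfy the assumption on centralisers. Let $M'$ be the corresponding variety for $G'$. Then $M=(M'\times Z^{2g})/F^{2g}$, where $F^{2g}$ multiplies the $a_i$ and $a_i'$. This action preserves $\omega$, $\mu$ and stability, so it preserves the class constructed on $M'$. Add to this class that of a nondegenerate invariant two-form on $Z^{2g}$, and take $F^{2g}$-invariants.
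\end{proof}

We end with the two cases of most interest.

\begin{cor}
\begin{enumerate}
\item Let $\Sigma$ be a closed orientable surface of genus at least two, and let $G$ be any connected reductive group. Then the intersection cohomology of $\mathrm{Hom}(\pi_1\Sigma,G)\git G$ is Lefschetz, with centre the dimension of this variety. In particular its intersection $E$-polynomial is palindromic.
\item Suppose that the classes $\cC_p$ are semisimple with connected centralisers, and that every solution with $c_p\in\cC_p$ is irreducible. Then $H^*(M)$ is Lefschetz of centre $\dim M$. This applies to the whole cohomology of the twisted character varieties of $\mathrm{SL}_n$.
\end{enumerate}
\end{cor}

\begin{proof}
Part 1 is the case $k=1$, $\cC_1=\{1\}$ of Theorem \ref{main}. In part 2, the variety $M=M^\circ$ has finite quotient singularities, so $IH^*(M)=H^*(M)$.
\end{proof}

\end{document}
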